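\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\A{\mathbb A}
\newcommand\D{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\G{\mathrm G}
\newcommand\bG{\overline{\mathrm G}}
\newcommand\HH{\mathrm H}
\newcommand\Gm{\mathbb G_m}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title[Lattices of minimal covolume]{On lattices of minimal covolume in simple Lie groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40 (primary); 11E57, 11R29, 20G30 (secondary)}

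\begin{abstract}
We find the lattices of minimal covolume in every simple Lie group of real rank at least two, and in $F_{4(-20)}$. They are non-uniform, with exactly one exception: in $\SU(2,2)$ the minimum is attained by a uniform lattice.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is Siegel's problem of finding the lattices of smallest covolume in a simple Lie group. We solve it for all groups of real rank at least two and for $F_{4(-20)}$. The answer was known for $\SL_2(\R)$ by Siegel \cite{Si}, for $\SL_2(\C)$ by Gehring, Marshall and Martin \cite{GM, MM}, and for $\Sp(m,1)$ by Emery and Kim \cite{EK}. In higher rank we know of two settled families: $\SL_N(\R)$, due to Thilmany \cite{Th}, and $\Sp_{2r}(\R)$, due to D\v{z}ambi\'c, Holm and K\"ohl \cite{DHK}. After our results the problem remains open only in the families $\SO(m,1)$ and $\SU(m,1)$, where non-arithmetic lattices have to be considered. For arithmetic lattices in these groups see \cite{B, BE, ES}.

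\medskip

Throughout, $H$ is a connected simple Lie group with trivial center which has real rank at least two or is $F_{4(-20)}$. We refer to it by the name of any locally isomorphic group. Its Haar measure $\mu$ is normalized so that the adjoint compact form of $\mathrm{Lie}(H)\otimes_\R\C$ has volume one. We write $\mu_0$ for the minimal covolume of a lattice in $H$.

The group $H$ comes from an absolutely simple algebraic group over $\R$ or over $\C$, and we call it \emph{real} or \emph{complex} accordingly. Let $n$ and $r$ be the dimension and the absolute rank of this algebraic group, and let $z$ be the order of the center of its simply connected form. Let $J$ be the list of the degrees of its Weyl group, and put
$$\gamma_j=\frac{(j-1)!}{(2\pi)^j},\qquad C=\prod_{j\in J}\gamma_j .$$
We call \emph{twisted} the odd degrees in type $A_r$, the degree $r$ (counted once) in type $D_r$, and the degrees $5$ and $9$ in type $E_6$. Let $s$ be the sum of $2j-1$ over the twisted degrees.

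To a real group $H$ we attach a field $\ell_0$ and a number $\lambda_0$. For some groups they are given in Table~1, where
$$\beta_r(q)=\frac12\prod_{i=1}^{r/2}(q^{4i-2}-1)\ \ (r\text{ even}),\qquad
\beta_r(q)=\frac12\prod_{i=1}^{r}\big(q^{i}+(-1)^i\big)\ \ (r\text{ odd}).$$
For all other real groups $\lambda_0=1$, and $\ell_0$ is $\Q$ if $H$ is an inner form of a split group and $\Q(\sqrt{-3})$ if it is not. Let $\chi_j$ be the character of $\ell_0$ if $j$ is twisted, and the trivial character otherwise. The absolute value of the discriminant of a number field $F$ is denoted by $\D_F$.

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
$H$ & $\ell_0$ & $p$ & $\lambda_0$\\
\hline
$\SL_m(\mathbb H)$ & $\Q$ & 2 & $\frac12\prod_{i=1}^m(2^{2i-1}-1)$\\
$\SU(a,b)$, $a-b\equiv2\ (4)$ & $\Q(\sqrt{-3})$ & 3 & $\frac12(3^{(a+b)/2}-1)$\\
$\SO(a,b)$, $a-b\equiv\pm3\ (8)$ & $\Q$ & 2 & $\frac12(2^r-1)$\\
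$\SO(a,b)$, $a-b\equiv4\ (8)$ & $\Q$ & 2 & $\frac16(2^r-1)(2^{r-1}-1)$\\
$\Sp(a,b)$ & $\Q$ & 2 & $\beta_r(2)$\\
$\SO^*(2r)$, $r$ even & $\Q$ & 2 & $\beta_{r-1}(2)$\\
$\SO^*(2r)$, $r$ odd & $\Q(\sqrt{-1})$ & 2 & $\beta_{r-1}(2)$\\
$E_{7(-5)}$ & $\Q$ & 2 & $\frac16(2^5-1)(2^9-1)(2^{14}-1)$\\
\hline
\end{tabular}
\vspace{3mm}
\caption{The groups with $\lambda_0\ne1$. The prime $p$ is used in Section~\ref{s:constr}.}
\end{table}

\begin{Theorem}
Suppose that $H$ is not $\SU(2,2)$. Then the lattices of minimal covolume in $H$ are non-uniform. They form two conjugacy classes if $H$ is $\SU(a,b)$ with $a+b$ odd, and a single class otherwise.
\begin{enumerate}
\item If $H$ is complex, they are defined over $\Q(\sqrt{-3})$ and
$$\mu_0=z\cdot3^{n/2}\prod_{j\in J}\gamma_j^2\,\zeta_{\Q(\sqrt{-3})}(j).$$
\item If $H$ is real, they are defined over $\Q$ and
$$\mu_0=\tau_0\,\lambda_0\,\D_{\ell_0}^{s/2}\prod_{j\in J}\gamma_j\,L(j,\chi_j),$$
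where $\tau_0=z$ if $\ell_0=\Q$, and $\tau_0=\gcd(z,2)$ otherwise.
\end{enumerate}
\end{Theorem}

The proof uses the method by which Belolipetsky and Emery \cite{BE} treated hyperbolic spaces of odd dimension. One bounds the covolume of a maximal arithmetic subgroup from below by Prasad's formula \cite{P}, controls the passage to the normalizer by class numbers as in \cite{BP}, and compares the result with an explicit candidate by means of discriminant bounds.

Two changes allow us to treat all types together and without a computer. First, we work with the adjoint group, as in the mass formulas of \cite{Gr, GHY}. The index of a principal subgroup in its normalizer, which involves units, is then replaced by local factors and a quotient of a narrow class group. Secondly, we use a dichotomy: either the class number is one, or the discriminant is so large that a crude bound for the class number is enough. It comes from applying discriminant bounds to Hilbert class fields, a classical idea (see \cite{Od, PY}). The case $\SL_N(\R)$ of Theorem~1 is quoted from \cite{Th}. The case $\Sp_{2r}(\R)$ is reproved along the way.

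\medskip

Whether the minimum is attained by a uniform or by a non-uniform lattice is a question going back to Lubotzky \cite{Lu}. Non-uniform lattices are expected to win in general (see \cite[Add.~1.6]{B}, and \cite{SG} for positive characteristic). Theorem~1 confirms this in higher rank apart from one group, and that group is a true exception.

\begin{Theorem}
The group $H=\mathrm{PSU}(2,2)$ has a unique conjugacy class of lattices of minimal covolume. These lattices are uniform. They come from a hermitian form for the extension $\Q(\zeta_5)|\Q(\sqrt5)$, and $\mu_0=1/72000$. The smallest covolume of a non-uniform lattice in $H$ is $1/25920$.
\end{Theorem}

A lattice of minimal covolume in a finite cover of $H$ contains the center, so the two theorems apply to such covers as well. We shall also see that the normalizer in $\Aut(H)$ of a minimal lattice meets every component of $\Aut(H)$. These normalizers therefore give the orbifolds of smallest volume modelled on the symmetric space of $H$.

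In large rank the uniform lattices are far from the minimum.

\begin{Theorem}
There is $\eta>0$ such that, if $r$ is large enough, every uniform lattice in $H$ has covolume at least $\exp(\eta r^2)\,\mu_0$.
\end{Theorem}

The paper is organized as follows. Section~\ref{s:prelim} gives the volume formula for adjoint groups. Its local factors are estimated in Section~\ref{s:local}, and its global factors in Section~\ref{s:class}. In Section~\ref{s:constr} we construct the candidates $\Gamma_0$ and count their conjugacy classes. Theorem~1 is proved in Sections~\ref{s:notA}--\ref{s:small}, Theorem~2 in Section~\ref{s:two}, and Theorem~3 in Section~\ref{s:growth}.

\section{Preliminaries on covolumes in adjoint groups}\label{s:prelim}

\subsection{}
Every lattice $\Gamma$ in $H$ is arithmetic \cite{Ma, Co, GS}. So there are a number field $k$ of degree $d$, an infinite place $v_0$, and an absolutely almost simple simply connected $k$-group $\G$ with the following properties. The adjoint group $\bG=\G/Z$ satisfies $\bG(k_{v_0})^\circ=H$, it is compact at the other infinite places, and $\Gamma$ is an arithmetic subgroup of $\bG(k)$ \cite[Prop.~1.2]{BP}.

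If $H$ is real, then $k$ is totally real, and we put $(d_0,\D_0)=(1,1)$. If $H$ is complex, then $k$ has exactly one complex place, and we put $(d_0,\D_0)=(2,3)$. The number of compact places is $e=d-d_0$.

Let $\ell$ be the smallest extension of $k$ over which $\G$ is inner. In type ${}^6D_4$ we take a cubic subextension instead. Put $\Delta=\D_\ell/\D_k^{[\ell:k]}$. The compact groups of types $A_r$ ($r\ge2$), $D_{2m+1}$ and $E_6$ are outer forms. Hence for these types $e>0$ implies that $\ell\ne k$ and that the compact places become complex in $\ell$.

We write $h_F$ and $h_F^+$ for the class number and the narrow class number of $F$. Set $h=1$ if $z=1$, set $h=(h_k^+)^2$ in type ${}^1D_{2m}$, and set $h=h_\ell^+$ in the other cases.

The Tamagawa number of $\G$ is $1$. That of $\bG$ is $\tau=\#\HH^0(k,Z^*)$, where $Z^*$ is the character group of $Z$ \cite{Ko2, Sa}. Thus $\tau$ equals $z$, $\gcd(z,2)$ or $1$ according as $[\ell:k]$ is $1$, $2$ or $3$.

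\subsection{}\label{ss:loc}
Let $v$ be a finite place whose residue field has $q$ elements. The Kottwitz homomorphism $\kappa_v$ maps $\bG(k_v)$ onto the group $\Xi_v$ of Frobenius invariants in the inertia coinvariants of $\pi_1(\bG)$. The group $\Xi_v$ acts faithfully on the absolute local Dynkin diagram, and $\ker\kappa_v$ preserves types in the building \cite{HR}. The description of $\tau$ just given applies locally to the order of $\Xi_v$, so $\#\Xi_v=\#\HH^0(k_v,Z^*)$.

For a facet $x$ of the building let $K_x\subset\bG(k_v)$ and $P_x\subset\G(k_v)$ be its stabilizers, and let $\Xi_x=\kappa_v(K_x)$. Let $M_x$ be the reductive quotient of the parahoric subgroup $P_x$. We denote by $|M_x|'$ the part prime to $q$ of its number of rational points.

A vertex of a quasi-split group will be called \emph{standard} if it is hyperspecial, or if the group is ramified and the vertex is special. Let $\mathcal M_v$ be the reductive quotient at a standard vertex of the quasi-split inner form of $\G$. Define
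$$\lambda(x)=\frac{|\mathcal M_v|'}{|M_x|'\cdot\#\Xi_x},\qquad
\cE_v=\frac{q^{\dim\mathcal M_v}}{\#\mathcal M_v(\mathbb F_q)},\qquad \cE=\prod_v\cE_v .$$
The order formulas for finite semisimple groups give $1<\cE_v<7/4$. If $[\ell:k]\le2$, then $\cE$ is the product of the $\zeta_k(j)$ for $j\in J$, except that $L_{\ell|k}(j)$ replaces $\zeta_k(j)$ when $\ell\neq k$ and $j$ is twisted.

Choose facets $x_v$ such that $K=\prod K_{x_v}$ is compact and open in $\bG(\A_f)$. Put $\bG_\infty=\bG(k\otimes\R)$ and $\Gamma_K=\bG(k)\cap\bG_\infty^\circ K$. Every lattice in $H$ lies in some $\Gamma_K$, because it is finitely generated and bounded at each finite place. By strong approximation, $\bG(k)\bG_\infty^\circ K$ is a normal subgroup of $\bG(\A)$ containing the image of $\G(\A)$. Let $c$ be its index, and write $\lambda_v=\lambda(x_v)$.

\begin{prop}\label{p:vol}
We have
$$\mu(H/\Gamma_K)=\frac{\tau}{c}\,\D_k^{n/2}\Delta^{s/2}\,C^d\,\cE\prod_v\lambda_v .$$
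For fixed $\G$ and $v$, the number $\lambda(x)$ is inversely proportional to $\vol(K_x)$.
\end{prop}

\begin{proof}
Let $\Lambda=\G(k)\cap\prod P_{x_v}$. When the simply connected compact form has volume one, Prasad's formula \cite[Thm.~3.7]{P} gives for $\Lambda$ the covolume
$$V=\D_k^{n/2}\Delta^{s/2}C^d\prod_v\frac{q^{(\dim M_{x_v}+\dim\mathcal M_v)/2}}{\#M_{x_v}(\mathbb F_q)}.$$
The groups $M_{x_v}$ and $\mathcal M_v$ have the same rank, so the factor at $v$ equals $\cE_v|\mathcal M_v|'/|M_{x_v}|'$. It is inversely proportional to $\vol(P_{x_v})$.

Define local measures by an invariant form of top degree on $\bG$ and by its pull-back to $\G$. The image of $\bG_\infty^\circ K$ in $\bG(k)\backslash\bG(\A)$ has Tamagawa measure $\tau/c$. The corresponding set for $\G$ has measure $1$. The volumes of the compact forms of $\G(k\otimes\R)$ and $\bG_\infty$ differ by the factor $z^d$. Therefore
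$$\mu(H/\Gamma_K)=\frac\tau c\,z^d\,V\prod_v\frac{\vol(P_{x_v})}{\vol(K_{x_v})}.$$

The map $\G(k_v)\to\bG(k_v)$ has kernel $Z(k_v)$ and cokernel $\HH^1(k_v,Z)$. The group $\G(k_v)$ is transitive on facets of a given type, so the image of $K_x$ in this cokernel is the full preimage of $\Xi_x$. Tate's local duality and Euler characteristic formula now give
$$\frac{\vol(K_x)}{\vol(P_x)}=\frac{\#\HH^1(k_v,Z)}{\#Z(k_v)\cdot\#\Xi_v}\,\#\Xi_x=\frac{\#\Xi_x}{|z|_v}.$$
The product of the $|z|_v$ over the finite places is $z^{-d}$.
\end{proof}

\subsection{}\label{ss:inv}
We recall the classification of inner forms (see \cite[\S\S1--2]{Ko1} and \cite[Ch.~6]{PR}). Let $\bG^*$ be quasi-split and adjoint. A class in $\HH^1(k_v,\bG^*)$ has an \emph{invariant} in the coinvariants of $\pi_1(\bG^*)$ under the local Galois group. For finite $v$ this is a bijection. A family of local classes, almost all trivial, comes from a global class if and only if its invariants have sum zero in the global coinvariants. The global class is then unique.

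The invariant of a real form is its Tits class. Among our groups $H$ it is non-zero exactly for those in Table~1. It is non-zero for the compact group $\SO(5)$, and zero for $\SU(4)$, $\SO(7)$ and $\SO(8)$.

\section{Estimating the local factors}\label{s:local}

The reductive quotients below are read off, up to isogeny, from the tables in \cite[\S4]{T}. Several of the factors were computed before in \cite{GHY, B, BE, EK}.

\begin{lemma}\label{l:one}
For given $\G$ and $v$, the minimum of $\lambda$ is attained only at vertices. We always have $\lambda(x)\ge1$. Equality holds only at standard vertices, and for the anisotropic group of type $A_2$ with $q=2$.
\end{lemma}

\begin{proof}
Let $y$ be a facet with $t\ge2$ vertices, one of which is $x$. The group $K_x\cap K_y$ has index at most $t$ in $K_y$. Its index in $K_x$ is at least the index of a parabolic subgroup of corank $t-1$ in $M_x(\mathbb F_q)$, which is at least $3^{t-1}>t$. So $\lambda(y)>\lambda(x)$.

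Suppose that $\G$ is inner of type $A_{N-1}$ over $k_v$, given by a division algebra of degree $t$. At every vertex $\#\Xi_x=t$ and
\begin{equation}\label{e:innerA}
\lambda(x)=\frac1t\prod_{i\le N,\ t\nmid i}(q^i-1).
\end{equation}
As $N\ge3$, the lemma follows in this case.

In the other cases let $r_v$ be the rank of $\G$ over the maximal unramified extension. At a non-standard vertex, \cite[Prop.~2.10(iv)]{P} bounds the factor in Prasad's formula from below by $q^{r_v+1}/(q+1)$. Hence $\lambda(x)\cdot\#\Xi_x$ exceeds $1$, $3$ and $6$ for $r_v=2$, $r_v=3$ and $r_v\geq4$ respectively. We have $\#\Xi_v\le4$, and $\#\Xi_v\le2$ if $r_v=3$.

If $r_v=2$, then $\Xi_v$ is trivial except for $B_2$ and ramified ${}^2A_3$. For these two types $\mathcal M_v=\Sp_4$, and $M_x$ is $\SO_4^\pm$ or $\SO_2^-\times\SO_3$, so $\lambda(x)\ge(q^2-1)/2$. If $r_v=1$, the type is ramified ${}^2A_2$ and all vertices are standard.
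\end{proof}

Put $\alpha_r(q)=\prod_{i=1}^{r-1}(q^i+(-1)^i)$. Note that $\alpha_r=2\beta_{r-1}$ for even $r$.

\begin{prop}\label{p:local}
Suppose that $\G$ is not quasi-split over $k_v$. In the following cases the minimum of $\lambda$ is attained on a single $\bG(k_v)$-orbit of vertices, and has the value shown.
\begin{enumerate}
\item Type $B_m$, or ramified ${}^2A_{2m-1}$: $(q^m-1)/2$.
\item Type $C_m$, or ramified ${}^2D_{m+1}$: $\beta_m(q)$.
\item Inner type $D_r$, given by a quadratic form: $\dfrac{(q^r-1)(q^{r-1}-1)}{2(q+1)}$.
\item Inner type $D_r$ with $r$ even, given by a skew-hermitian form over the quaternion division algebra: $\alpha_r(q)/2$.
\item Type $E_7$: $\dfrac{(q^5-1)(q^9-1)(q^{14}-1)}{2(q+1)}$.
\end{enumerate}
We also have the following bounds.
\begin{enumerate}
\item[(6)] If $\G$ is quaternionic of type $D_r$ and splits over an unramified extension, then $\lambda\ge\alpha_r(q)/2$. For odd $r$, $\lambda\ge\alpha_r(q)$.
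\item[(7)] In unramified type ${}^2A_{2m-1}$ with $m\ge3$, $\lambda\ge(q^{2m}-1)/(q+1)$.
\item[(8)] In inner type $A_{2m-1}$ with $t$ even, $\lambda\ge\frac12\prod_{i=1}^m(q^{2i-1}-1)$. Equality holds exactly at the vertices for $t=2$, and these form a single orbit.
\end{enumerate}
\end{prop}

\begin{proof}
Let $u_m=|\Un_m|'=\prod_{i\le m}(q^i-(-1)^i)$. Then $1\le u_m/q^{m(m+1)/2}\le3/2$. We write $\binom mi_{q^2}$ for the Gaussian binomial coefficient. In cases (1), (2) and (5) the group $\Xi_v$ has order two and its generator acts on the diagram as Frobenius does, so $\#\Xi_x=2$ for all $x$.

(1) For $1\le i\le m$, the group $M_x$ is the product of $\SO^-_{2i}$ and a group of type $B_{m-i}$ or $C_{m-i}$. So $\lambda=\frac12\binom mi_{q^2}(q^i-1)$. For $i<m$ the binomial coefficient exceeds $q^m$, and the minimum is at $i=m$.

(2) For $0\le i\le m/2$, the group $M_x$ is the product of $\Un_{m-2i}$ and a group of type $B_i$ or $C_i$ over $\mathbb F_{q^2}$. Hence $|M_x|'$ lies between $0.9$ and $1.5$ times
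$$q^{m(m+1)/2-i(2m-1-4i)}.$$
The exponent has a unique maximum, at $i=m/2$ for even $m$ and at $i=0$ for odd $m$. As $1.5/0.9<q$, this vertex minimizes $\lambda$.

(3) Here $M_x=\SO^-_{2i}\times\SO^-_{2r-2i}$ with $1\le i\le r/2$, and
$$\lambda(x)\cdot\#\Xi_x=\binom ri_{q^2}\frac{(q^i-1)(q^{r-i}-1)}{q^r+1}.$$
For $i=1$ we have $\#\Xi_x=2$. For $i\ge2$ the right hand side is at least $q^2$ times larger, and $\#\Xi_x\le4$.

(4), (6) Now $M_x=\SO^\pm_{2i}(\mathbb F_{q^2})\times\Un_{r-2i}$ with $i\le r/2$. The value $i=0$ occurs in two situations: for inner forms with $r$ even, where $\#\Xi_x=2$, and for outer forms with $r$ odd, where $\#\Xi_x=1$. In both $|\mathcal M_v|'/u_r=\alpha_r(q)$. In the remaining situations this quotient is multiplied by $(q^r+1)/(q^r-1)$ for even $r$, and by its inverse for odd $r$. For $i\ge1$ we have $\#\Xi_x\le4$ and
$$|M_x|'\le\tfrac{15}8\,q^{-i(2r+1-4i)}u_r .$$
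This is less than $u_r/16$ for $i<r/2$, and less than $u_r/2$ for $i=r/2$. Both assertions follow.

(5) The five groups $M_x$ have dimensions $79$, $63$, $35$, $33$ and $25$. The order formulas show that the first one, ${}^2E_6\times\Un_1$, has the largest $|M_x|'$.

(7) We have $\lambda(x)\cdot\#\Xi_x=u_{2m}/(u_iu_{2m-i})$ with $i\le m$ odd. For $i=1$ the group $\Xi_x$ is trivial and we get the stated value. For $i\ge3$ we get $\lambda\ge\frac29q^{6m-9}>q^{2m}$.

(8) For $t\ge4$, the factors of \eqref{e:innerA} with $i=2,4,\dots,t-2$ have product greater than $t/2$.
\end{proof}

All the expressions in the proposition increase with $q$. The value in (3) equals $\alpha_r(q)/2$ for $r=4$ and is smaller for $r>4$. So it bounds $\lambda$ from below for every non-split inner form of type $D_r$.

\section{Estimating the index $c$ and the discriminants}\label{s:class}

\begin{prop}\label{p:c}
We have $c\le\tau h$. If $\ell=k$ or $\Delta>1$, then $c\le h$.
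\end{prop}

\begin{proof}
Embed $Z$ in the torus $T_1=\mathrm R_{\ell|k}\Gm$, or in $T_1=\Gm^2$ for type ${}^1D_{2m}$. Put $S=T_1/Z$ and $\G'=(\G\times T_1)/Z$.

The map $\G'\to\bG$ is onto on rational and on adelic points, by Hilbert's Theorem~90. The map $\G'\to S$ has kernel $\G$, so it is onto on $\A_f$-points. By the Hasse principle for $\G$, the group $S(k)^+=S(k)\cap S(k\otimes\R)^\circ$ lifts to $\G'(k)\cap\G'(k\otimes\R)^\circ$. Let $S_v^0$ be the kernel of the Kottwitz homomorphism on $S(k_v)$. A lift of an element of $S_v^0$ preserves types, so it can be chosen to fix $x_v$. Using real and strong approximation, we conclude that $c$ is at most the order of
$$Q=S(\A_f)\Big/S(k)^+\cdot\mathrm{im}\,T_1(\A_f)\cdot{\textstyle\prod_v}S_v^0 .$$

If $S\simeq T_1$, then $Q$ is a quotient of the narrow class group of $T_1$, which has order $h$. This covers the inner forms and type ${}^2D_{2m}$. It also covers the triality forms, by the isogeny $y\mapsto y^2/N_{\ell|k}(y)$.

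In the remaining cases $Z=\{y: y\bar y=1,\ y^z=1\}$. For odd $z$ this is the kernel of $y\mapsto y(y/\bar y)^{(z-1)/2}$, so again $S\simeq T_1$.

For even $z$ the map $y\mapsto((y/\bar y)^{z/2},y\bar y)$ identifies $S$ with $(T_1/\Gm)\times\Gm$. The first factor contributes to $Q$ a quotient of $\Cl^+(\ell)$. Modulo this subgroup, $Q$ is a quotient of $\Cl^+(k)/N_{\ell|k}\Cl^+(\ell)$. By class field theory the last group is trivial if $\Delta>1$, and has order $2=\tau$ otherwise.
\end{proof}

With Proposition~\ref{p:vol} and Lemma~\ref{l:one} this gives our basic inequality. For $\mu=\mu(H/\Gamma_K)$,
\begin{equation}\label{e:basic}
\mu\ \ge\ \frac1h\,\D_k^{n/2}\Delta^{s/2}C^d\,\cE\prod_v\lambda_v\ >\ \frac1h\,\D_k^{n/2}\Delta^{s/2}C^d .
\end{equation}
Both bounds may be multiplied by $\tau$ if $\ell=k$ or $\Delta>1$.

\begin{lemma}\label{l:disc}
Let $F$ be a number field of degree $m$ and signature $(r_1,r_2)$. Then $h_F^+\le\D_F$, and
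\begin{gather}
h_F\le(m!/m^m)^2(4/\pi)^{2r_2}\zeta_F(2)\,\D_F,\label{e:mink}\\
\log\D_F\ge2.608\,m+\tfrac23r_1-8/h_F,\qquad
\log\D_F\ge2.608\,m-8/h_F^+.\label{e:odl}
\end{gather}
\end{lemma}

\begin{proof}
There are at most $M^2\zeta_F(2)$ ideals of norm at most $M$. Taking for $M$ the Minkowski bound gives \eqref{e:mink}. We have $h_F^+\le2^{r_1-1}h_F$ if $r_1>0$, and $\zeta_F(2)\le\zeta(2)^m$. Hence $h^+_F/\D_F\le2^{m-1}\zeta(2)^m(m!/m^m)^2$, which is less than $1$ for $m\ge3$. For quadratic fields a count of reduced forms gives $h^+_F\le\D_F/2$, and $h_F\le\D_F/3$ in the imaginary case.

For \eqref{e:odl} we use Weil's explicit formula as in \cite[\S2]{Od}. Let $f$ be an even, smooth, rapidly decreasing function with $f(0)=1$, such that $f$ and its Fourier transform are non-negative. Put $g(x)=f(x)/\cosh(x/2)$. Then, unconditionally,
\begin{multline*}
\log\D_F\ge m\Big(\gamma+\log8\pi-\int_0^\infty\frac{1-g(x)}{2\sinh(x/2)}\,dx\Big)\\
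+r_1\Big(\frac\pi2-\int_0^\infty\frac{1-g(x)}{2\cosh(x/2)}\,dx\Big)-4\int_0^\infty f(x)\,dx,
\end{multline*}
where $\gamma$ is Euler's constant. For $f(x)=\cosh(x/2)^{-2}$ the three integrals are $\frac12+\log2$, $\frac\pi2-\frac23$ and $2$. So $\log\D_F\ge2.608\,m+\frac23r_1-8$. Now apply this to the Hilbert class field and to the narrow Hilbert class field of $F$.
\end{proof}

\subsection{}\label{ss:fields}
We need a few classical facts on small fields (see \cite{Od} and its references).
\begin{itemize}
\item The smallest discriminants of totally real fields are $5,8,12$ in degree two, $49,81$ in degree three, and $725$ in degree four. Those of discriminant $5$, $8$ and $49$ have narrow class number one.
\item With one complex place, the minima in degrees three and four are $23$ and $275$.
\item Every quartic field has $\D_F\ge117$, and $\Q(\zeta_5)$ is the only one with $\D_F=125$. Every sextic field has $\D_F\ge9747$.
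\end{itemize}

For our field $k$, inequality \eqref{e:odl} reads
\begin{equation}\label{e:k}
\log\D_k\ge3.274\,d-1.34(d_0-1)-8/h_k .
\end{equation}
Let $e\ge1$. From the list above for $d\le4$ and from \eqref{e:k} we get
\begin{equation}\label{e:seven}
\D_k\ge7^e\D_0\ \text{ if }k\ne\Q(\sqrt5),\qquad \D_k\ge12^e\D_0\ \text{ if }h_k>1.
\end{equation}
In the same way, if $[\ell:k]=2$ and $d\ge2$, then
\begin{equation}\label{e:ell}
\D_\ell\ge117\cdot50^{d-2},\qquad \log\D_\ell\ge5.216\,d-8/h .
\end{equation}

Suppose that $\ell$ is quartic and $h>1$. Then $\D_\ell>600$, and $\D_\ell>12000$ if $h\geq8$. Since $h\le\D_\ell$, it follows that
\begin{equation}\label{e:quartic}
\D_\ell^2/h>12000,\qquad \D_\ell^{5/2}/h>10^6 .
\end{equation}
The first inequality also holds for $h=1$. If $k=\Q(\sqrt5)$, then $\ell\neq k$ implies $\Delta\ge5$. For quadratic $\ell|\Q(\sqrt5)$ we therefore have
\begin{equation}\label{e:five}
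\Delta^{s/2}/h\ge5^{s/2},\qquad\text{and}\qquad \Delta^{5/2}/h>320\ \text{ if }h>1 .
\end{equation}

\section{Construction and uniqueness of $\Gamma_0$}\label{s:constr}

\subsection{}
We choose a group $\G_0$ as follows.
\begin{itemize}
\item If $H$ is complex, $\G_0$ is the split group over $\Q(\sqrt{-3})$.
\item If $H$ is real and not $\SU(2,2)$, we take $(k,\ell)=(\Q,\ell_0)$. We require $\G_0$ to be quasi-split at all primes, except at the prime $p$ if $H$ occurs in Table~1.
\item If $H=\SU(2,2)$, we take $(k,\ell)=(\Q(\sqrt5),\Q(\zeta_5))$ and require $\G_0$ to be quasi-split at all finite places.
\end{itemize}
Such a group exists by Section~\ref{ss:inv}. The prime $p$ does not split in $\ell_0$, so the invariant at $p$ is determined by the one at infinity.

Let $\Gamma_0$ be any group $\Gamma_K$ for which each $x_v$ minimizes $\lambda$. Here $h=1$, so $c=1$ by Proposition~\ref{p:c}. By Propositions~\ref{p:vol} and~\ref{p:local}, the covolume of $\Gamma_0$ is the number given in Theorem~1. For $\SU(2,2)$ the functional equation gives the covolume
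$$2\cdot2^{-6}\,\zeta_k(-1)L_{\ell|k}(-2)\zeta_k(-3)=2^{-5}\cdot\frac1{30}\cdot\frac45\cdot\frac1{60}=\frac1{72000}.$$

\emph{From now on $\mu_0$ denotes the covolume of $\Gamma_0$.} Its Euler product $\cE_0$ is less than $1.5$ for complex $H$, less than $1.6$ for $\SU(a,b)$, less than $2.3$ for the other real groups of type $A$, and less than $2$ in the remaining cases.

\subsection{}
We check that $\Gamma_0$ is non-uniform if $H\ne\SU(2,2)$, that is, that $\G_0$ is isotropic. This is clear for complex $H$. For real $H$ we use the Hasse principle for varieties of parabolic subgroups \cite{Ha}. The Galois group acts on the Dynkin diagram through complex conjugation, so the type of a real parabolic subgroup is Galois stable. It thus occurs at every quasi-split place.

For the groups of Table~1 we need a proper type which occurs over both $\R$ and $\Q_p$. In the classical cases we take the stabilizer of a line over the underlying division algebra, isotropic if there is a form. For $E_{7(-5)}$ the two Tits indices are equal.

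For $\SU(2,2)$ there is a compact place, and $\Gamma_0$ is uniform.

\begin{prop}\label{p:uniq}
The lattices $\Gamma_0$ form two conjugacy classes in $H$ if $H=\SU(a,b)$ with $a+b$ odd, and one class otherwise. Each class is stable under $\Aut(H)$.
\end{prop}

\begin{proof}
The place $v_0$ does not split in $\ell$. So the outer automorphism group has the same points over $k$ as over $k_{v_0}$. Two choices of $\G_0$ therefore have the same class at $v_0$ after applying an outer automorphism. Then they have the same class at all places, and they are isomorphic by Section~\ref{ss:inv}.

For the same reason, an outer automorphism which fixes the class at $v_0$ fixes the global class, and so it lifts to a $k$-automorphism of $\G_0$. Together with real approximation, this shows that each component of $\Aut(H)$ contains an automorphism of $\G_0$. For complex $H$ we allow it to be semilinear.

At a given place, the vertices which minimize $\lambda$ form one orbit of the adjoint group. This follows from Proposition~\ref{p:local}, and from \cite[\S2.5, \S4]{T} for standard vertices. The only exception is the ramified type ${}^2A_{2m}$ at the prime $3$. It has two orbits, and no automorphism exchanges them.

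Since $c=1$, groups $K$ which are conjugate in $\bG(\A_f)$ are conjugate under $\bG(k)\cap\bG_\infty^\circ$. This bounds the number of classes from above and shows that they are stable under $\Aut(H)$. In the exceptional case the two classes are distinct: an element of $H$ conjugating one lattice to the other is rational, and $\Gamma_K$ determines the $x_v$ by strong approximation.
\end{proof}

To prove Theorems~1 and~2 we must show that $\mu>\mu_0$ for every $\Gamma_K$ which is not of the form $\Gamma_0$. For $\SL_N(\R)$ with $N\ge3$ this is Thilmany's theorem \cite{Th}, which says that $\SL_N(\Z)$ is the only lattice of minimal covolume up to automorphisms. In Sections~\ref{s:notA}--\ref{s:small} we assume that $H$ is neither $\SL_N(\R)$ nor $\SU(2,2)$.

\section{Proof of Theorem 1: compact places, types other than $A$}\label{s:notA}

In this section and the next we assume that $e\ge1$, and we show that $\mu>\mu_0$.

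\subsection{}
We first leave aside $B_2$ and $D_4$. Put $\epsilon=0$ if $z=1$, put $\epsilon=1$ if $z=2$, and put $\epsilon=2$ otherwise. Then $h\le\D_k^\epsilon\Delta$ by Lemma~\ref{l:disc}. Define
$$T=7^{n/2-\epsilon}C,\qquad T'=5^{n/2}C,\qquad U=\mu_0\big/\big(\D_0^{n/2-\epsilon}C^{d_0}\big).$$
If $k\ne\Q(\sqrt5)$, then \eqref{e:basic} and \eqref{e:seven} give $\mu/\mu_0>T^e/U$. If $k=\Q(\sqrt5)$, then \eqref{e:basic} and \eqref{e:five} give $\mu/\mu_0>T'/U$. Table~2 lists bounds for these numbers, valid for all $H$ of the given type.

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|c|}
\hline
type & $T>$ & $T'>$ & $U<$\\
\hline
$G_2$ & $40$ & $3.8$ & $2$\\
$B_3,\ C_3$ & $20$ & $4.1$ & $14$\\
$B_4,\ C_4$ & $9\cdot10^4$ & $1500$ & $378$\\
$B_5,\ C_5$ & $10^{10}$ & $2\cdot10^7$ & $2^{16}$\\
$D_5$ & $2\cdot10^5$ & $5000$ & $193536$\\
$D_6$ & $4\cdot10^{11}$ & $3\cdot10^8$ & $2^{53/2}$\\
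$F_4,\ E_6,\ E_7,\ E_8$ & $10^9$ & $10^9$ & $2\cdot10^8$\\
\hline
\end{tabular}
\vspace{3mm}
\caption{Comparison with $\Gamma_0$}
\end{table}

The table extends to higher ranks. From Table~1 we have $U<2^{r(r+1)/2+1}$ in types $B_r$ and $C_r$ with $r\geq5$, and $U<2^{(r^2+2r+5)/2}$ in type $D_r$. Passing from $r-1$ to $r$ multiplies these bounds by at most $2^{r+1/2}$. It multiplies $T$ and $T'$ by more than $2^{2r-2}$, because $n/2=\sum_{j\in J}(j-\frac12)$ and $5^{j-1/2}\gamma_j>2^j$ for $j\ge8$.

Thus $T>U$ in all cases, and $T'>U$ except possibly for $B_3$, $C_3$ and $D_5$. It remains to consider these three types over $k=\Q(\sqrt5)$.

In type $D_5$ we have $\ell\ne k$, and \eqref{e:five} supplies the extra factor $5^{9/2}$. This is enough.

In types $B_3$ and $C_3$ we have $\mu>2T'C\prod\lambda_v$ and $\mu_0<4C\lambda_0$. This settles the case $\lambda_0=1$. Otherwise $H=\SO(5,2)$. The invariants at infinity then have non-zero sum, so $\G$ is not split at some finite place. There $\lambda_v\ge\lambda_0$ by Proposition~\ref{p:local}(1).

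\subsection{}\label{ss:D4}
In type $D_4$ we have $n/2=14$, $s=7$ and $\log C=-21.0350\ldots$, and
$$\mu_0<190\,\D_0^{14}C^{d_0},\qquad \log\mu_0<-15.7 .$$
Also $7^{14}C>496$ and $5^{14}C>4.4$.

Let $\ell\ne k$. If $h=1$ and $k\neq\Q(\sqrt5)$, then $\mu>496^e\,\D_0^{14}C^{d_0}$. If $h=1$ and $k=\Q(\sqrt5)$, then $\mu>4.4\cdot5^{7/2}C$. If $h>1$, put $t=[\ell:k]$, so that
$$\mu>\D_k^{14-7t/2}\,\D_\ell^{5/2}\,C^d .$$
Here $\log\D_k\ge1.5(d-1)$ by \eqref{e:seven}, an inequality which also holds for $\Q(\sqrt5)$. Moreover $\log\D_\ell\ge2.608\,td-4$ by \eqref{e:odl}. So $\log\mu>2.5\,d-20.5\ge-15.5$ for both values of $t$.

Let $\ell=k$. Then $\tau=4$ and $h\le\min(4^eh_k^2,\D_k^2)$. If $h_k>1$, then \eqref{e:seven} and $12^{12}C>6000$ give $\mu>6000^e\,\D_0^{12}C^{d_0}>\mu_0$. If $h_k=1$ and $k\ne\Q(\sqrt5)$, then $\mu>4\cdot124^e\,\D_0^{14}C^{d_0}>\mu_0$.

Finally, if $\ell=k=\Q(\sqrt5)$, then $H$ is $\SO(4,4)$ or $\SO(6,2)$. We have $\mu>17\,C\prod\lambda_v$ and $\mu_0<8C\lambda_0$. For $\SO(6,2)$ the invariants again force a non-split finite place, where $\lambda_v\ge\lambda_0$.

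\subsection{}
In type $B_2$ we have $\log C=-9.2355\ldots$ and $\mu>2\D_k^5C^d/h_k^+$. For real $H$, $\mu_0=1/2880$ and $\log\mu_0<-7.9$. For complex $H$, $\mu_0<7\cdot10^{-6}$ and $\log\mu_0<-11.8$.

If $h_k>1$, then $h_k^+\le\D_k$ and \eqref{e:k} give
$$\log\mu>3.86\,d-15.31-5.36(d_0-1).$$
This exceeds $-7.6$ in the real case and $-9.1$ in the complex case.

If $h_k=1$, then $\mu>2^{2d_0-d}\D_k^5C^d$. For $d\ge5$, inequality \eqref{e:k} gives $\log\mu>-6.5$ in the real case and $\log\mu>-11.75$ in the complex case. For complex $H$ and $d=3,4$, the discriminants $23$ and $275$ give $\mu>10^{-5}$. For real $H$ and $d=2,3,4$, we get $\mu>10^{-3}$ as soon as $\D_k\ge12,\ 81,\ 725$ respectively.

The remaining fields have $\D_k=5$, $8$ or $49$, and $h_k^+=1$. For the last two, $2\D_k^5C^d>5\cdot10^{-4}$. For $\Q(\sqrt5)$ the invariant of $\SO(5)$ forces a non-split finite place. There $q\ge4$ and $\lambda_v\ge15/2$, so $\mu>4.4\cdot10^{-4}>\mu_0$.

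\section{Proof of Theorem 1: compact places, type $A$}\label{s:A}

\subsection{}
Let $\G$ have type $A_{N-1}$ with $N\geq3$, and let $e\ge1$. Then $\ell|k$ is quadratic and $\ell$ has at most two real places. Comparing Euler factors, we find $\cE\ge\zeta_k(2)L_{\ell|k}(3)$ and then $\zeta_\ell(2)/\cE\le(\zeta(2)/\zeta(3))^d$. So \eqref{e:mink} gives
\begin{equation}\label{e:hA}
\frac h\cE\le\frac{\pi^2}8\Big(\frac{(2d)!}{(2d)^{2d}}\Big)^2\Big(\frac{16\,\zeta(2)}{\pi^2\zeta(3)}\Big)^d\D_\ell\le\frac{30}{20^d}\,\D_\ell .
\end{equation}
Indeed, $20^d$ times the coefficient of $\D_\ell$ in the middle term is largest for $d=5$, where it is less than $28$.

\subsection{}
Let $H$ be complex, so that $d\ge3$. We have $\mu_0<1.5\,N\,3^{n/2}C^2$.

For $N=3$ we have $\log C=-8.4962\ldots$, and the logarithm of this upper bound is less than $-11$. On the other hand $\mu\ge\D_\ell^2C^d\cE/h$. If $h=1$, then \eqref{e:ell} gives $\log\mu>1.935\,d-16>-10.2$. If $h>1$, then \eqref{e:hA} gives
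$$\log\mu\ge\log\D_\ell-5.501\,d-3.41 .$$
For $d\le10$ we use $\log\D_\ell\ge5.216\,d-4$. For $d\ge11$ we use $\log\D_\ell\ge2\log\D_k\ge6.548\,d-18.68$. In both ranges $\log\mu>-10.6$.

Now pass from $N-1$ to $N\ge4$. Our lower bound for $\mu$ is multiplied by at least $\D_k^{N-1/2}\gamma_N^d$. Our upper bound for $\mu_0$ is multiplied by at most $\frac43\,3^{N-1/2}\gamma_N^2$. By \eqref{e:seven} the first factor is the larger one, since $7^{N-1/2}\gamma_N>3$.

\subsection{}
Let $H$ be real, so that $N\ge5$. We claim that
$$\D_\ell^{\,t}/h\ge(117\cdot50^{d-2})^t\qquad\text{for }t\ge6 .$$
By \eqref{e:ell} it suffices to check this for $t=6$ and $h>1$. In that case $\D_\ell^6/h\ge\D_\ell^5$, and $5(5.216\,d-4)\ge6\log(117\cdot50^{d-2})$ for $d\geq2$.

For odd $N$ we have $s\ge n/2$, so $\D_k^{n/2}\Delta^{s/2}\ge\D_\ell^{n/4}$. For even $N$ we have $\D_k^{n/2}\Delta^{s/2}=\D_k^{(N+1)/2}\D_\ell^{s/2}$. Insert the claim and $\D_k\ge5^{d-1}$ into \eqref{e:basic}. The resulting bounds increase with $d$, because $7^{n/2}C>1$ for $N\ge5$ and $5^{n/2}C>1$ for $N\ge6$. Putting $d=2$, and bounding $\mu_0$ from Table~1, we obtain
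\begin{align*}
\mu&>117^{n/4}C^2, & \mu_0&<1.6\cdot3^{s/2}C & &(N\text{ odd}),\\
\mu&>5^{(N+1)/2}117^{s/2}C^2, & \mu_0&<1.6\cdot3^{(s+N)/2}C & &(N\text{ even}).
\end{align*}

For $N=5$ these give $\log\mu>-11.6$ and $\log\mu_0<-11.9$. For $N=6$ they give $\log\mu>-13.7$ and $\log\mu_0<-14.8$. Passing from $N$ to $N+2$ multiplies the quotient of the two bounds by at least $39^{N+1/2}\gamma_{N+1}\gamma_{N+2}$. This exceeds $1$, because $\gamma_j>1/540$ for all $j$.

\section{Proof of Theorem 1: no compact places}\label{s:small}

\subsection{}\label{ss:cplx}
Let $H$ be complex and $k$ imaginary quadratic. Recall that $\mu_0<1.5\,z\,3^{n/2}C^2$.

If $\ell=k$, then $h_k\le\D_k/3$ gives $\mu>z\,3^{n/2}C^2(\D_k/3)^3$. This exceeds $\mu_0$ unless $k=\Q(\sqrt{-3})$. For that field $c=1$ and all $q\ge3$. By Lemma~\ref{l:one} we get $\mu\geq\mu_0$, with equality only for $\Gamma_0$.

If $[\ell:k]=2$, then \eqref{e:quartic} gives
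$$\mu>148\cdot3^{n/2}C^2\,(\D_k/3)^{n/2-4}\Delta^{s/2-2}.$$
This is enough if $z\le98$. Otherwise the type is $A_{z-1}$ and both exponents exceed $z$. As $\D_k\ge4$ or $\Delta\ge2$, the last two factors then have product at least $(4/3)^z>z$.

If $[\ell:k]=3$, then $\mu>3^{7/2}\,9747^{5/2}C^2>\mu_0$.

\subsection{}
For the rest of this section $H$ is real and $k=\Q$. A triality form has $\mu>23^{5/2}C>190\,C$, so it is excluded by the bound for $\mu_0$ in Section~\ref{ss:D4}.

If $\ell$ is quadratic, then $s\ge7$ and $\mu\ge\tau h^{-1}\D_\ell^{s/2}C\,\cE\prod\lambda_v$. We have
\begin{equation}\label{e:quad}
\D_\ell^{s/2}/h\ge5^{s/2}\qquad\text{unless $\ell$ is $\Q(\sqrt{-3})$ or $\Q(\sqrt{-1})$}.
\end{equation}
Indeed, $h=1$ for $\D_\ell\le11$, and $12^{s/2-1}\ge5^{s/2}$.

\subsection{}
Suppose that $H$ is an inner form of a split group. Then $\ell$ is $\Q$ or real quadratic.

Let $\ell=\Q$. Then $\mu/\mu_0=\lambda_0^{-1}\prod\lambda_v$, and Lemma~\ref{l:one} settles the case $\lambda_0=1$. If $H$ is in Table~1, then $\G$ is non-split at some prime. For $\SL_m(\mathbb H)$ this prime can be chosen with even local index. By Proposition~\ref{p:local} and the remark after it, the factor at this prime is at least $\lambda_0$, and it is larger unless the prime is $2$. So $\mu\ge\mu_0$. Equality forces all other vertices to be standard, which gives $\Gamma_0$.

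Let $\ell$ be real quadratic. Then $\mu>\tau\,5^{s/2}C\prod\lambda_v$, which exceeds $\mu_0$ if $\lambda_0=1$. The other cases are as follows.
\begin{itemize}
\item For $\SO(a,b)$ we have $\mu_0/C<\frac43\cdot4^{r-1/2}<5^{r-1/2}$.
\item For $\SL_m(\mathbb H)$ we have $\mu_0/C<2.3\,m\,2^{m^2}<5^{m^2-(m+1)/2}=5^{s/2}$, since $m\ge3$.
\item For $\SO^*(2r)$ with $r\ge6$ even, the underlying quaternion algebra ramifies at infinity, hence at some prime. There $\lambda_v\ge\lambda_0$ by Proposition~\ref{p:local}(2) and (6), while $\mu_0<8\lambda_0C$.
\end{itemize}
The group $\SO^*(8)$ is covered as $\SO(6,2)$.

\subsection{}
Suppose that $H$ is an outer form. Then $\ell$ is imaginary quadratic and $\tau=\tau_0$.

Let $\lambda_0=1$. If $\ell\ne\Q(\sqrt{-3})$, then $\mu/\mu_0>(4/3)^{7/2}/2>1$. If $\ell=\Q(\sqrt{-3})$, we apply Lemma~\ref{l:one}.

Let $H=\SU(a,b)$ with $a+b=2m\ge6$ and $a-b\equiv2\pmod4$. Some prime has an invariant with non-zero image in $\Z/2\Z$. If this prime splits in $\ell$, the local index is even. By Proposition~\ref{p:local}(1), (7) and (8), its factor is at least $(q^m-1)/2$. For $\ell\ne\Q(\sqrt{-3})$ we get
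$$\frac\mu{\mu_0}>\Big(\frac43\Big)^{(m-1)(2m+1)/2}\frac{2^m-1}{1.6\,(3^m-1)}.$$
The right hand side exceeds $1.2$ for $m=3$ and increases with $m$. For $\ell=\Q(\sqrt{-3})$, a prime $q\ge5$ has a factor larger than $\lambda_0$. So does the inert prime $2$, since $(4^m-1)/3>\lambda_0$. Only the prime $3$ remains, and it gives $\mu\geq\mu_0$ with equality only for $\Gamma_0$.

Finally, let $H=\SO^*(2r)$ with $r\ge5$ odd. Here $\cE$ depends on $\ell$ only through $L_{\ell|\Q}(r)$, so $\cE_0/\cE<\zeta(5)<1.04$. The quaternion algebra ramifies at some prime $q$. The factor there is at least $\beta_{r-1}(q)$ if $q$ ramifies in $\ell$, and at least $\alpha_r(q)$ if it does not. We have
$$\frac{\alpha_r(2)}{\beta_{r-1}(2)}=2\prod_{i=1}^{(r-1)/2}\frac{2^{2i}+1}{2^{2i-1}+1}\ge\frac{10}3\Big(\frac{17}9\Big)^{(r-3)/2},\qquad
\frac{\beta_{r-1}(3)}{\beta_{r-1}(2)}\ge\Big(\frac32\Big)^{(r-1)^2/2}.$$
Both quotients exceed $1.6\,(4/3)^{r-1/2}$. This excludes $\ell=\Q(\sqrt{-3})$. It also shows that $\prod\lambda_v\ge\beta_{r-1}(2)=\lambda_0$ for every $\ell$, so \eqref{e:quad} excludes the fields with $\D_\ell>4$. For $\ell=\Q(\sqrt{-1})$ we get $\mu\geq\mu_0$, with equality only for $\Gamma_0$.

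\medskip

Together with Section~\ref{s:constr}, this proves Theorem~1.

\section{Proof of Theorem 2}\label{s:two}

\subsection{}
Let $H=\SU(2,2)$. The field $\ell$ is a totally complex quadratic extension of $k$. We have $\log C=-14.0559\ldots$ and $\log\mu_0<-11.18$, and \eqref{e:basic} reads
$$\mu\ge(\D_k\D_\ell)^{5/2}C^d\,\cE/h .$$

Suppose that $d\ge2$ and $k\ne\Q(\sqrt5)$. If $h>1$, then \eqref{e:seven}, \eqref{e:ell} and \eqref{e:hA} give $\log\mu>1.627\,d-14.28>-11.03$. If $h=1$ and $d=2$, then $\D_k\D_\ell\ge8\cdot117$ and $\log\mu>-11.01$. If $h=1$ and $d\ge3$, then \eqref{e:seven} and \eqref{e:ell} give $\log\mu>-10.76+0.58(d-3)$. In all cases $\mu>\mu_0$.

Suppose that $k=\Q(\sqrt5)$. Then $\mu>2\cdot5^{15/2}C^2\Delta^{5/2}/h$. If $\Delta\ge6$, then $\Delta^{5/2}/h\ge6^{5/2}$ by \eqref{e:five}, and $\mu>1.9\cdot10^{-5}>\mu_0$. If $\Delta=5$, then $\ell=\Q(\zeta_5)$. By Lemma~\ref{l:one} we have $\mu\ge\mu_0$, with equality only for $\Gamma_0$.

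\subsection{}
It remains to consider $k=\Q$, which includes all non-uniform lattices. For $\ell=\Q(\sqrt{-3})$ the smallest covolume is
$$2\cdot2^{-3}\,|\zeta(-1)L_{\ell|\Q}(-2)\zeta(-3)|=\frac14\cdot\frac1{12}\cdot\frac29\cdot\frac1{120}=\frac1{25920}.$$
It is attained in the quasi-split group, hence by a non-uniform lattice. For any other $\ell$ the argument for \eqref{e:quad} gives $\D_\ell^{5/2}/h\ge4^{5/2}>1.6\cdot3^{5/2}$, so the covolume is larger. With Proposition~\ref{p:uniq}, this proves Theorem~2.

\section{Growth of uniform covolumes and proof of Theorem 3}\label{s:growth}

\subsection{}
Let $\Gamma_K$ be uniform, so that $\G$ is anisotropic, and let $r$ be large. The constants below are absolute. By Stirling's formula $\log C$ is at least a positive multiple of $r^2\log r$. By Theorem~1, $\log(\mu_0/C^{d_0})=O(r^2)$. If $e\ge1$, then \eqref{e:basic} and Lemma~\ref{l:disc} give $\mu>C^{d_0+1}$, which is more than we need.

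\subsection{}
Let $e=0$. Quadratic, hermitian and skew-hermitian forms of large dimension which define groups of types $B$, $C$, $D$ are isotropic at all finite places. Here they are also isotropic at infinity, and hence globally by the Hasse principle \cite[Ch.~6]{PR}. So $\G$ has type $A_{N-1}$, and $s/2=N^2/4+O(N)$.

If $k$ or $\ell$ differs from the corresponding field of $\G_0$, the bounds of Section~\ref{ss:cplx} and \eqref{e:quad}, with the full exponents of the discriminants retained, give
$$\mu/\mu_0\ge(4/3)^{N^2/4-O(N)} .$$

Otherwise $\mu/\mu_0=\lambda_0^{-1}\prod\lambda_v$. By \eqref{e:innerA}, a place of local index $t$ has $\log_2\lambda_v\ge(1-1/t)N^2/2-O(N)$.

If $\G$ is inner, it is given by a division algebra of degree $N$. Some finite place then has $t\ge3$, so that $\log_2\lambda_v\ge N^2/3-O(N)$, while $\log_2\lambda_0\le N^2/4$.

If $\G$ is outer, its algebra is not split, because an indefinite hermitian form of dimension $N\ge3$ over $\ell$ is isotropic. Some finite place then has $t\ge2$, so that $\log_2\lambda_v\ge N^2/4-O(N)$, while $\log\lambda_0=O(N)$. This proves Theorem~3.

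\end{document}
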